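\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Multi-frequency operators with positive Lyapunov exponent]{Anderson localization and absolute continuity of the integrated density of states for multi-frequency Schr\"odinger operators with positive Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
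We consider analytic quasiperiodic Schr\"odinger operators on $\Z$ with several frequencies. The frequency vector is any Diophantine vector, and nothing is assumed about the size of the potential. For every analytic potential, we prove that the integrated density of states is absolutely continuous on the set of energies with positive Lyapunov exponent. For almost every analytic potential, we prove Anderson localization on this whole set, for almost every phase and with decay at the Lyapunov rate. The exceptional set of potentials depends neither on the frequency nor on the coupling constant.
\end{abstract}
\maketitle

\section{Introduction and main results}
This paper concerns the operators
\begin{equation}\label{model}
H(\theta)=\Delta+v(\theta+x\omega)\delta_{x,y},\quad x,y\in\Z,
\end{equation}
where $(\Delta\psi)(x)=\psi(x+1)+\psi(x-1)$, the phase $\theta$ and the frequency $\omega$ lie in $\T^b=\R^b/\Z^b$, and $v:\T^b\to\R$ is real analytic. The Lyapunov exponent is
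$$L(E)=\lim_{n\to\infty}\frac1n\int_{\T^b}\ln\|M_n(\theta,E)\|\,d\theta,\qquad M_n(\theta,E)=\prod_{x=n}^{1}\begin{pmatrix}E-v(\theta+x\omega)&-1\\1&0\end{pmatrix}.$$
It is continuous in $E$ \cite{Bou05}, so $\mathcal E_+:=\{E\in\R:L(E)>0\}$ is open.

Two things are expected on $\mathcal E_+$ for every Diophantine $\omega$. The first is Anderson localization for a.e.\ $\theta$, that is, pure point spectrum with exponentially decaying eigenfunctions. The second is absolute continuity of the integrated density of states (IDS). Bourgain and Goldstein \cite{BG00} proved localization after discarding an unspecified null set of frequencies. For $b=1$ this defect has just been removed, by Cao, Shi and Zhang \cite{CSZ26} at large coupling and by Ge and Jitomirskaya \cite{GJ26} on all of $\mathcal E_+$. The latter work also proves absolute continuity of the IDS there. Both proofs use that, up to shifts, each energy has a bounded number of resonant phases. For $b\ge2$ the resonant phases fill hypersurfaces, and to our knowledge both questions have remained open.

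Here we settle the second question for \textbf{every analytic potential}, and the first for \textbf{almost every analytic potential, simultaneously for all Diophantine frequencies and all couplings}.

\subsection{Main results}
\underline{The frequency.} We call $\omega$ Diophantine if, for some $\tau,\gamma>0$, it belongs to
$${\rm DC}_{\tau,\gamma}=\{\omega\in\T^b:\ \dist(k\cdot\omega,\Z)\ge\gamma|k|^{-\tau}\text{ for all }k\in\Z^b\setminus\{0\}\}.$$
We may and do take $\tau$ and $1/\gamma$ to be integers.

\underline{The measure on potentials.} Fix any $\rho>0$. Let $\xi=(\xi_k)_{k\in\Z^b}$ be independent and uniformly distributed in $[-1,1]$, and put
$$w_\xi(\theta)=\sum_{k\in\Z^b}\xi_ke^{-\rho|k|}e_k(\theta),\qquad e_k(\theta)=\cos(2\pi k\cdot\theta)+\sin(2\pi k\cdot\theta).$$
The $e_k$ form an orthonormal basis of $L^2(\T^b,\R)$, and $w_\xi$ is real analytic.

\begin{thm}\label{thmAL}
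Let $b\ge2$, and let $\mathcal U$ be a finite-dimensional space of real analytic functions on $\T^b$. For almost every $\xi$, the following holds for every potential
$$v=u+tw_\xi,\qquad u\in\mathcal U,\quad t\ne0,$$
and every Diophantine $\omega$. For a.e.\ $\theta$, each nonzero polynomially bounded solution of $H(\theta)\psi=E\psi$ with $E\in\mathcal E_+$ satisfies
\begin{equation}\label{rate}
\lim_{|x|\to\infty}\frac{\ln(|\psi(x)|+|\psi(x+1)|)}{|x|}=-L(E).
\end{equation}
In particular, $H(\theta)$ has Anderson localization on $\mathcal E_+$.
\end{thm}

\begin{rem}
Taking $\mathcal U=\R v_0$ for an arbitrary analytic $v_0$, we obtain the conclusion for all the potentials $\lambda(v_0+tw_\xi)$ with $\lambda t\ne0$. This is typicality in the sense of prevalence \cite{HSY92}. Since $\dim\mathcal U$ is arbitrary, the exceptional potentials are avoided by typical families with any finite number of parameters. We do not prove that there are no exceptional potentials. For $b\ge2$ that problem remains open.
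\end{rem}

The second result has no exceptional set. Let $\mathcal N$ be the density of states measure, whose distribution function is the IDS. It is the weak limit of the normalized eigenvalue counting measures of the restrictions of $H(\theta)$ to large boxes, averaged over $\theta$.

\begin{thm}\label{thmAC}
Let $b\ge1$, let $v$ be any real analytic function on $\T^b$, and let $\omega$ be Diophantine. Then $\mathcal N$ is absolutely continuous on $\mathcal E_+$. More precisely, for each compact interval $I'\subset\mathcal E_+$ and each $p>0$ there is $C$ such that
\begin{equation}\label{modulus}
\mathcal N(U)\le C\,|\ln\Leb(U)|^{-p}\quad\text{for all Borel }U\subset I'\text{ with }\Leb(U)\le\tfrac12.
\end{equation}
\end{thm}

One has $\mathcal E_+=\R$ for all $\omega$ in each of the two cases below, by \cite{Bou05} and \cite{Her83} respectively.

\begin{cor}
The IDS is absolutely continuous on $\R$ for every Diophantine $\omega$ if
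\begin{itemize}
\item[\textbf{(1)}] $v=\lambda v_0$, with $v_0$ analytic and non-constant and $|\lambda|>\lambda_0(v_0)$; or
\item[\textbf{(2)}] $v(\theta)=\sum_{j=1}^b2\lambda_j\cos2\pi\theta_j$, with $\max_j|\lambda_j|>1$.
\end{itemize}
\end{cor}

We deduce Theorem \ref{thmAC} from a criterion valid on every lattice $\Z^d$. In that setting $\Delta$ in \eqref{model} is the nearest-neighbor Laplacian on $\Z^d$, and $x\omega=\sum_{i}x_i\omega_i$ with arbitrary $\omega_1,\dots,\omega_d\in\T^b$. A box is a product of intervals, $Q_K=\{x:|x|\le K\}$, and $H_\Lambda$ is the Dirichlet restriction to $\Lambda$.

\begin{thm}\label{thmZd}
Let $v$ be real analytic, $I$ a bounded open interval, and $\nu\in(0,1)$. Call a box $\Lambda\subset\Z^d$ $K$-admissible if $Q_{K^\nu}\subset\Lambda\subset Q_K$. Assume:
\begin{itemize}
\item[\textbf{(B)}] For all large $K$, all $E\in I$ and all $\theta$, there is a $K$-admissible $\Lambda$ such that every solution of $H(\theta)\psi=E\psi$ on $Q_K$ satisfies $|\psi|\le e^{-K^\nu}\max_{Q_{K+1}}|\psi|$ on the outer boundary of $\Lambda$.
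\item[\textbf{(W)}] Given $a,p>0$, for all large $K$, all $E\in I$ and all $K$-admissible $\Lambda$,
$$\Leb\{\theta:\dist(E,\Spec H_\Lambda(\theta))\le e^{-K^a}\}\le K^{-p}.$$
\end{itemize}
Then \eqref{modulus} holds for each compact interval $I'\subset I$ and each $p>0$.
\end{thm}

Estimates of this kind are the usual output of multi-scale analysis on $\Z^d$ \cite{BGS02,Bou07,JLS20}. We verify them only for $d=1$.

\subsection{Related work}
\subsubsection{Anderson localization}
For $b=1$ and a prescribed Diophantine frequency, the first results concerned large cosine-like potentials \cite{Sin87,FSW90}. Eliasson \cite{Eli97} obtained pure point spectrum for general large analytic potentials. Jitomirskaya \cite{Jit99} treated the almost Mathieu operator whenever $L>0$, and suggested that positivity of $L$ should suffice in general. Cao, Shi and Zhang \cite{CSZ26} proved localization at large coupling for every non-constant analytic function of one variable, on every lattice $\Z^d$. Other proofs are in \cite{WYZ26} (for trigonometric polynomials) and \cite{LWYZ26}. On $\Z$, Ge and Jitomirskaya \cite{GJ26} then proved \eqref{rate} on $\mathcal E_+$ for all analytic one-frequency potentials, outside a zero-dimensional set of phases.

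For $b\ge2$, the localization theorems of \cite{BG00,BGS02,Bou07,GSV16,JLS20} all remove frequencies. Varying the potential instead is an idea of Chan \cite{Cha08} and Chulaevsky \cite{Chu14}, who used it at large coupling with non-analytic variations.

\subsubsection{Regularity of the IDS}
For $b=1$, absolute continuity on $\mathcal E_+$ was proved by Goldstein and Schlag \cite{GS08} for a.e.\ frequency, and by Ge and Jitomirskaya \cite{GJ26} for a class of frequencies containing the Diophantine ones. Avila and Damanik \cite{AD08} treated the non-critical almost Mathieu operator. Li, Wang, You and Zhou \cite{LWYZ26} treated large one-variable potentials on $\Z^d$, answering a question of Eliasson. For $b\ge2$, the general result known to us is the modulus of continuity $\exp(-|\ln|E-E'||^c)$ of \cite{GS01}, which does not exclude a singular IDS.

\subsection{Main ideas and new ingredients of the proof}
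Our only substantial input is the large deviation theorem for determinants. As in \cite{GS08,CSZ26}, we study finite-volume eigenvalues as functions of the phase (Rellich functions). Unlike those works, we need neither eigenvalue separation nor transversality.

\subsubsection{Analyticity without separation}
Near most phases, all Rellich functions of a box are holomorphic on a polydisc of polynomially small radius, however close they are to one another (Lemma \ref{rellich}). By Cartan's estimate, two such functions are either rarely close, or close on a whole polydisc. In the second case their gradients are close too. So the gradient of an eigenvalue is inherited from scale to scale, even through resonances, and is rarely small. A change of variables then gives Theorem \ref{thmAC}. Lower bounds on the slopes of Rellich functions were used for the same purpose in \cite{GS08}.

\subsubsection{Resonances form lattices}
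A resonance that persists on a polydisc identifies one Rellich function with a translate of another. Two resonances of the same type therefore give an approximate period. These periods span a lattice which cannot have full rank, so the rank is constant over a long range of scales. At the top of that range resonances are very sparse (Proposition \ref{sparse}). This holds for every potential, and it replaces the initial step of a perturbative multi-scale analysis. In \cite{Bou07}, a comparable sparseness is obtained by removing frequencies. Sites at which the Rellich functions have no such extension are counted by the mass transport principle (see \cite{BLPS99}).

\subsubsection{Elimination of double resonances}
When $b\ge2$, values at $K$ points of an orbit can be prescribed by a trigonometric polynomial of degree $K^{1-\varepsilon}$. An analytic perturbation can thus destroy resonances of size $e^{-K^{1-\varepsilon}}$, and sparseness provides exactly this precision. Doing so at many phases at once makes the failure probability small enough for a union bound over all frequencies. The passage to localization follows the general scheme of \cite{BG00}.

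\subsection{Organization of the paper}
The resonance analysis in \S\ref{res} applies to all analytic potentials. Theorem \ref{thmAL} is proved in \S\ref{AL}. Theorems \ref{thmZd} and \ref{thmAC} are proved in \S\ref{AC}, which uses only \S\ref{green} and \S\ref{rel}. The appendix proves two standard estimates.

\subsection{Some notation in the paper}
\begin{itemize}
\item $|\cdot|$ is the maximum norm of a vector or the cardinality of a set. $D(\theta,r)$ is the polydisc $\{z\in\C^b:|z-\theta|<r\}$. We identify $\omega$ with its lift to $[0,1)^b$.
\item $f_\Lambda(\theta,E)=\det(H_\Lambda(\theta)-E)$, $f_\emptyset=1$, and $G_\Lambda=(H_\Lambda(\theta)-E)^{-1}$. The entries of $M_n$ are such determinants, up to sign.
\item The positive constants $C,c$ and the meaning of ``large'' may depend on the fixed data, but not on scales, phases or energies. ``Dyadic'' means a power of $2$.
\item For $\omega\in{\rm DC}_{\tau,\gamma}$ put $\chi=1/(\tau+2)$. The Erd\H os--Tur\'an--Koksma inequality \cite{KN74} gives, for every cube $P\subset\T^b$ and every $\theta$,
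\begin{equation}\label{disc}
\big|\,|\{1\le x\le K:\theta+x\omega\in P\}|-K\Leb(P)\big|\le C(b,\tau,\gamma)K^{1-\chi}.
\end{equation}
In particular, $K$ consecutive points of an orbit are $CK^{-\chi/b}$-dense.
\end{itemize}

\section{Resonance analysis}\label{res}
\subsection{Green's function estimates}\label{green}
Let $d=1$, let $v$ be analytic and let $\omega\in{\rm DC}_{\tau,\gamma}$. Fix a compact interval $I\subset\mathcal E_+$, put $L_0=\min_IL$, and fix $0<\kappa<L_0/100$.

\begin{prop}\label{ldt}
\textbf{\textup{(1)}} There is $\sigma\in(0,1)$ such that, for all $E\in I$ and all long intervals $\Lambda$,
$$\Leb\{\theta:\ln|f_\Lambda(\theta,E)|<|\Lambda|L(E)-|\Lambda|^{1-\sigma}\}\le e^{-|\Lambda|^\sigma}.$$
\textbf{\textup{(2)}} For each $\kappa'>0$ there are $C\ge1$ and $c>0$ such that $|f_\Lambda(z,E)|\le Ce^{|\Lambda|(L(E)+\kappa')}$ for all intervals $\Lambda$, all $E\in I$ and $|\Im z|\le c$.
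\end{prop}

Part \textbf{(1)} is the large deviation theorem for determinants of Goldstein and Schlag; see \cite[\S2]{GS08} and \cite[\S2]{GSV19}. Part \textbf{(2)} is proved in the appendix.

\begin{defn}
Given $\theta$ and $E\in I$, a site $x$ is \emph{$\ell$-regular} if $|f_{x+Q_\ell}(\theta,E)|\ge e^{(2\ell+1)(L(E)-\kappa)}$. The set of all other sites is denoted by $S_\ell(\theta,E)$. We put $\delta_\ell=\exp(-\ell^{\sigma/2})$.
\end{defn}

For $\Lambda=[a,a']$ and $y\le y'$, Cramer's rule gives $|G_\Lambda(y,y')|=|f_{[a,y-1]}f_{[y'+1,a']}/f_\Lambda|$. So if $\ell$ is large and $x$ is $\ell$-regular, then
\begin{equation}\label{G}
|G_{x+Q_\ell}(y,y')|\le e^{-L(E)|y-y'|+5\kappa\ell}.
\end{equation}
By the Poisson formula, every solution of $H(\theta)\psi=E\psi$ on $x+Q_\ell$ then satisfies
\begin{equation}\label{poisson}
|\psi(x)|\le e^{-(L(E)-6\kappa)(\ell+1)}\max_\pm|\psi(x\pm(\ell+1))|.
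\end{equation}

\begin{lem}\label{basic}
Let $A=(b+1)/\chi$. The following hold for large $\ell$ and all $E\in I$.
\begin{itemize}
\item[\textbf{(1)}] For every $\theta$, any $\ell^A$ consecutive sites include an $\ell$-regular one.
\item[\textbf{(2)}] If $x\in S_\ell(\theta,E)$, then $\dist(E,\Spec H_{x+Q_\ell}(\theta))\le\delta_\ell/2$.
\item[\textbf{(3)}] If $\Lambda$ is an interval with $|\Lambda|\ge2\ell+1$, then
$$\Leb\{\theta:\dist(E,\Spec H_\Lambda(\theta))\le e^{-L_0\ell}\}\le|\Lambda|e^{-\ell^\sigma}.$$
\end{itemize}
\end{lem}

\begin{proof}
Write $F=f_{Q_\ell}(\cdot,E)$, $m=2\ell+1$ and $L=L(E)$.

\textbf{(1)} By Proposition \ref{ldt}, $F_*:=\max_{\T^b}|F|\ge e^{m(L-\kappa/2)}\ge1$, and $|F|\le e^{C\ell}$ on a fixed strip. The three lines theorem gives $|F|\le2F_*$ for $|\Im z|\le c/\ell$. Hence $|\nabla F|\le C\ell F_*$ on $\T^b$, and $|F|\ge F_*/2$ on a cube of side $c/\ell$. Apply \eqref{disc} to this cube.

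\textbf{(2)} Let $x=0$ and suppose the distance exceeds $\delta_\ell/2$. Then $F$ has no zero in $D(\theta,r)$, where $r=c\delta_\ell$. On this polydisc $g=m(L+\kappa/6)+\ln C-\ln|F|$ is pluriharmonic and nonnegative, and $g(\theta)\ge m\kappa$. Harnack's inequality on complex lines gives $g\ge m\kappa/3$ on $D(\theta,r/2)$. So $\ln|F|\le m(L-\kappa/6)+C$ on a real cube of measure $r^b>e^{-m^\sigma}$. This contradicts Proposition \ref{ldt} \textbf{(1)}.

\textbf{(3)} Outside a set of the stated measure, every $x$ with $x+Q_\ell\subset\Lambda$ is $\ell$-regular. Suppose that $H_\Lambda(\theta)$ nevertheless has an eigenvalue within $e^{-L_0\ell}$ of $E$, with an eigenvector $\phi$ such that $\max|\phi|=|\phi(y)|=1$. Choose $x+Q_\ell\subset\Lambda$ with $x$ closest to $y$. Each endpoint of this interval is an endpoint of $\Lambda$ or is at distance at least $\ell$ from $y$. By \eqref{G}, $1\le(m+2)e^{-L_0\ell+5\kappa\ell}$, which is false.
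\end{proof}

\subsection{Rellich functions}\label{rel}
In this subsection $d$ and $\omega$ are arbitrary. For a box $\Lambda$, let $\widetilde H_\Lambda$ be $H_\Lambda$ with $v$ replaced by the sum of its Fourier modes $|k|\le|\Lambda|$. These matrices are uniformly bounded on a fixed complex strip. The \emph{Rellich functions of $\Lambda$} are the eigenvalues $E_1^\Lambda(\theta)\le\dots\le E_{|\Lambda|}^\Lambda(\theta)$ of $\widetilde H_\Lambda(\theta)$. They are $C$-Lipschitz, they differ from the ordered eigenvalues of $H_\Lambda(\theta)$ by at most $Ce^{-c|\Lambda|}$, and $E_j^{x+\Lambda}(\theta)=E_j^\Lambda(\theta+x\omega)$.

\begin{lem}\label{rellich}
There is $C_1=C_1(b)$ such that the following holds for large $K$, $|\Lambda|\le K$ and $r>0$. For $\theta$ outside a set of measure at most $K^{C_1}r$, all Rellich functions of $\Lambda$ extend holomorphically to $D(\theta,r)$ and are bounded there by $C$.
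\end{lem}

\begin{proof}
We may assume $r\le K^{-C_1}$. Let $q$ be the largest number of distinct eigenvalues of $\widetilde H_\Lambda(z)$, $z\in\C^b$, and set
$$\mathcal D(z)=\det\big(\operatorname{tr}\widetilde H_\Lambda(z)^{i+j}\big)_{0\le i,j<q}.$$
Where there are $q$ distinct eigenvalues, $\mathcal D$ is the square of their Vandermonde determinant times the product of their algebraic multiplicities. Elsewhere it vanishes. So $\mathcal D$ is a nonzero trigonometric polynomial, of degree at most $K^3$. On a polydisc without zeros of $\mathcal D$, the distinct eigenvalues neither collide nor split. They are therefore holomorphic, and they keep their order at real points. It remains to find such polydiscs.

Up to a monomial, $\mathcal D$ is a polynomial $p(\zeta)$ in $\zeta_j=e^{2\pi iz_j}$, of degree at most $n=2K^3$ in each variable. A polynomial $g$ of one variable and degree at most $n$ satisfies $|g'|\le T|g|$ at distance at least $n/T$ from its roots. This excludes a subset of the unit circle of measure at most $Cn^2/T$. Apply this, with Fubini's theorem, to every derivative $\partial^\alpha p$ and every variable. For $\theta$ outside a set of measure $Cn^{b+2}/T$, we get $p(\zeta)\ne0$ and
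$$|\partial^\alpha p(\zeta)|\le T^{\alpha_1+\dots+\alpha_b}|p(\zeta)|\quad\text{for all }\alpha.$$
By Taylor's formula, $\mathcal D$ has no zero in $D(\theta,c/T)$. Take $T=c/r$.
\end{proof}

We use Cartan's estimate in the following form, proved in the appendix.

\begin{lem}\label{cartan}
There is $c_0=c_0(b)\in(0,1)$ with the following property. If $F$ is holomorphic and bounded by a fixed constant on $D(\theta_0,r)$, and $S\ge1$, then either $|F|\le e^{-S}$ on $D(\theta_0,c_0r)$, or
$$\Leb\{\theta\in\R^b:|\theta-\theta_0|<c_0r,\ |F(\theta)|\le e^{-S^2}\}\le Ce^{-cS}r^b.$$
\end{lem}

\subsection{Counting resonances}
We return to the setting of \S\ref{green}. For a given large $\ell$, write $m=2\ell+1$ and $E_i=E_i^{Q_\ell}$. Lemma \ref{basic} \textbf{(2)} gives
\begin{equation}\label{sing}
x\in S_\ell(\theta,E)\ \Longrightarrow\ \min_j|E-E_j(\theta+x\omega)|\le\delta_\ell.
\end{equation}
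Let $\mathcal M\subset\T^b\times\{1,\dots,m\}$ be a measurable set, whose elements we call \emph{marked}. Define
$$R(\theta,i;K,\delta)=\{x\in Q_K:\ |E_i(\theta)-E_j(\theta+x\omega)|\le\delta\text{ for some }j\},$$
and define $R^{\mathcal M}$ in the same way, requiring in addition that $(\theta+x\omega,j)$ be marked. The next lemma shows that it is enough to count marked resonances.

\begin{lem}\label{transport}
Let $D,T\ge1$. For $\theta$ outside a set of measure at most $m^2/T$, every marked pair $(\theta,i)$ satisfies
$$|R^{\mathcal M}(\theta,i;2K,2\delta)|\le D\ \Longrightarrow\ |R(\theta,i;K,\delta)|\le TD.$$
\end{lem}

\begin{proof}
Let $\mathcal M'$ consist of the marked pairs that satisfy the first inequality. By translation invariance,
$$\sum_i\int\mathbf 1_{\mathcal M'}(\theta,i)\,|R(\theta,i;K,\delta)|\,d\theta\le\sum_j\int|W_j(\theta)|\,d\theta,$$
where $W_j(\theta)$ is the set of $(x,i)$ with $x\in Q_K$, $(\theta-x\omega,i)\in\mathcal M'$ and $|E_i(\theta-x\omega)-E_j(\theta)|\le\delta$. Fix $(x_0,i_0)\in W_j(\theta)$. Each $(x,i)\in W_j(\theta)$ has $x_0-x\in R^{\mathcal M}(\theta-x_0\omega,i_0;2K,2\delta)$. Hence $|W_j(\theta)|\le mD$, and the right-hand side is at most $m^2D$. Apply Chebyshev's inequality.
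\end{proof}

\begin{prop}\label{sparse}
For each $\varepsilon\in(0,1)$ there is $\beta>0$ with the following property. Let $N$ be large and $\ell=\lceil(\ln N)^{8/\sigma}\rceil$. There is a set $Y_N$ with $\Leb(Y_N)\le(\ln N)^{-2}$ such that, if $\theta\notin Y_N$, $E\in I$ and $0\in S_\ell(\theta,E)$, then
$$|S_\ell(\theta,E)\cap Q_K|\le K^\varepsilon\quad\text{for some integer }K\in[N^\beta,N].$$
\end{prop}

\begin{proof}
\underline{Step 1: the set $Y_N$.} Let $r=m^{-C_1-1}$. Tile $\T^b$ by cubes of side $s$, where $\frac{c_0r}{2(b+4)}\le s\le\frac{c_0r}{b+4}$. Call a tile \emph{good} if it contains a point $\theta'$ such that all $E_i$ extend to $D(\theta',2r)$. By Lemma \ref{rellich}, the other tiles have total measure at most $1/\ell$. We put them into $Y_N$. Mark $(\theta,i)$ if $\theta$ lies in a good tile.

For a tile $P$ with center $\theta_P$, let $P^*=\R^b\cap D(\theta_P,c_0r)$. Suppose that $P$ is good, $x\in Q_{2N}$, and $P+x\omega$ meets a good tile. Then each function $F=E_i-E_j(\cdot+x\omega)$ is holomorphic and bounded on $D(\theta_P,r)$. Apply Lemma \ref{cartan} with $S^2=\ell^{\sigma/2}/2$, so that $S\ge\frac12(\ln N)^2$ and $4\delta_\ell\le e^{-S^2}$. Whenever the first alternative fails, add $\{\theta\in P:|F(\theta)|\le4\delta_\ell\}$ to $Y_N$. The total measure added is at most $CNm^2e^{-cS}\le1/N$.

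Let $\beta_1=\varepsilon/(4b(\tau+1))$ and $K_l=\lfloor N^{\beta_1^l}\rfloor$ for $0\le l\le b+1$. For each $l$, add to $Y_N$ the exceptional set of Lemma \ref{transport} with $K=K_l$, $\delta=2\delta_\ell$ and $D=T=K_l^{\varepsilon/2}$. Altogether $\Leb(Y_N)\le2/\ell\le(\ln N)^{-2}$.

\underline{Step 2: approximate periods.} Let $\theta,E$ be as in the statement, and let $P$ be the tile containing $\theta$. By \eqref{sing}, there is $i$ with $|E_i(\theta)-E|\le\delta_\ell$. Label each $x\in R^{\mathcal M}(\theta,i;2N,4\delta_\ell)$ by the tile containing $\theta+x\omega$ and by an index $j$ as in the definition of $R^{\mathcal M}$. There are at most $\ell^C$ labels. Since $\theta\notin Y_N$,
\begin{equation}\label{persist}
|E_i-E_j(\cdot+x\omega)|\le e^{-S}\quad\text{on }P^*.
\end{equation}
Let $\Gamma$ be the set of $(y,p)\in\Z\times\Z^b$ such that $|y|\le4N$, the vector $\zeta=y\omega-p$ has $|\zeta|\le s$, and
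$$|E_i(\eta+\zeta)-E_i(\eta)|\le2e^{-S}\quad\text{whenever }\eta,\eta+\zeta\in P^*.$$
If $x,x'$ have the same label, then $(x-x',p)\in\Gamma$ for some $p$. Indeed, $\theta+x\omega$ and $\theta+x'\omega$ lie in one tile, which determines $p$. By \eqref{persist}, both $E_i(\eta)$ and $E_i(\eta+\zeta)$ are within $e^{-S}$ of $E_j(\eta+x\omega)=E_j(\eta+\zeta+x'\omega)$.

\underline{Step 3: $\Gamma$ does not span $\R^{b+1}$.} Suppose that $(y_q,p_q)\in\Gamma$, $0\le q\le b$, are independent. Put $\zeta_q=y_q\omega-p_q$. The determinant $M$ of these $b+1$ integer vectors satisfies $1\le|M|\le N^C$. Let $\eta\in P$ and $Y=e^{S/2}$. By \eqref{disc}, there is $(y,p)$ with $1\le y\le Y$ and
$$|y\omega-p-(\eta-\theta)/M|\le CY^{-\chi/b}.$$
By Cramer's rule, $M(y,p)=\sum_qa_q(y_q,p_q)$ with integers $|a_q|\le N^CY$. So $\zeta=\sum_qa_q\zeta_q$ satisfies $|\theta+\zeta-\eta|\le N^CY^{-\chi/b}$, and in particular $|\zeta|\le2s$.

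Follow the points $\theta+\sum_q\lfloor ta_q\rfloor\zeta_q$ for $0\le t\le1$, making simultaneous jumps one at a time. This is a path from $\theta$ to $\theta+\zeta$ with $\sum_q|a_q|$ steps of the form $\pm\zeta_q$. It stays within $(b+1)s$ of the straight segment, hence in $P^*$. Since $E_i$ is Lipschitz,
$$|E_i(\eta)-E|\le\delta_\ell+N^C\big(Ye^{-S}+Y^{-\chi/b}\big)\le e^{-cS}.$$
This holds for every $\eta\in P$. Lemma \ref{basic} \textbf{(3)}, applied to $\Lambda=Q_\ell$ at the scale $\lfloor S^{1/2}\rfloor$, now gives $\Leb(P)\le m\exp(-\ell^c)$. This contradicts $\Leb(P)\ge\ell^{-C}$.

\underline{Step 4: choice of scale.} Let $V_l$ be the span of $\Gamma\cap\{|y|\le4K_l\}$. These $b+2$ nested spaces have dimension at most $b$, so $V_l=V_{l+1}$ for some $l\le b$. The space $V_{l+1}$ is spanned by integer vectors of size at most $5K_{l+1}$. Hence it is orthogonal to a nonzero $(a,k)\in\Z\times\Z^b$ of size at most $CK_{l+1}^b$.

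Let $(y,p)\in\Gamma$ with $|y|\le4K_l$. Then $ay+k\cdot p=0$, that is,
$$(a+k\cdot\omega)\,y=k\cdot(y\omega-p).$$
If $k=0$, then $y=0$. Otherwise the Diophantine condition gives $|y|\le C|k|^{\tau+1}\le CK_l^{\varepsilon/4}$. So each label occurs at most $CK_l^{\varepsilon/4}$ times in $Q_{2K_l}$, and
$$|R^{\mathcal M}(\theta,i;2K_l,4\delta_\ell)|\le\ell^CK_l^{\varepsilon/4}\le K_l^{\varepsilon/2}.$$
As $\theta\notin Y_N$, Lemma \ref{transport} gives $|R(\theta,i;K_l,2\delta_\ell)|\le K_l^\varepsilon$. By \eqref{sing}, this set contains $S_\ell(\theta,E)\cap Q_{K_l}$. Take $K=K_l$ and $\beta=\beta_1^b/2$.
\end{proof}

Sparse resonances make a generalized eigenvalue very close to a finite-volume one.

\begin{lem}\label{quasi}
Let $E\in I$, and let $\psi$ be a polynomially bounded solution of $H(\theta)\psi=E\psi$ with $\psi(0)\ne0$. For $\ell$ large depending on $\psi$, we have $0\in S_\ell(\theta,E)$. If moreover $K\ge\ell^4$ and $|S_\ell(\theta,E)\cap Q_K|\le D\le K^{1/2}$, then
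$$\dist(E,\Spec H_\Lambda(\theta))\le e^{-cK/D}\quad\text{for some interval }\Lambda\subset Q_K.$$
\end{lem}

\begin{proof}
The first claim follows from \eqref{poisson}. For the second, each of $[1,K/2]$ and $[-K/2,-1]$ contains a run of at least $K/(5D)$ consecutive $\ell$-regular sites. Let $x^\pm$ be their midpoints. Iterating \eqref{poisson} inside the runs gives $|\psi(x^\pm)|\le e^{-L_0K/(20D)}\max_{Q_K}|\psi|$. For $\Lambda=(x^-,x^+)$ we have
$$\|(H_\Lambda(\theta)-E)\psi|_\Lambda\|\le|\psi(x^-)|+|\psi(x^+)|,\qquad\|\psi|_\Lambda\|\ge|\psi(0)|,$$
and the claim follows.
\end{proof}

\section{Anderson localization}\label{AL}
In this section $b\ge2$, $v=u+tw_\xi$, $\omega\in{\rm DC}_{\tau,\gamma}$ and $\varepsilon=\chi/20$.

\subsection{Elimination of double resonances}
Let ${\rm DR}_K$ be the set of $\theta$ for which there are disjoint intervals $\Lambda,\Lambda'\subset[-e^{K^\varepsilon},e^{K^\varepsilon}]$, each with at most $K$ sites, such that
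$$\dist(\Spec H_\Lambda(\theta),\Spec H_{\Lambda'}(\theta))\le e^{-K^{1-\varepsilon}}.$$

\begin{prop}\label{elim}
For almost every $\xi$, for all $u\in\mathcal U$, $t\ne0$ and Diophantine $\omega$, we have $\Leb({\rm DR}_K)\le e^{-K^\varepsilon}$ for all large $K$.
\end{prop}

Put $J=\lceil K^{2\varepsilon}\rceil$ and $s=\exp(-(\tau+5)K^\varepsilon)$. The next lemma is the only place where $b\ge2$ is used.

\begin{lem}\label{interp}
Let $K$ be large, depending on $b,\tau,\gamma$. Let $X\subset\T^b$ be a union of $2J$ orbit segments, each with at most $K$ points, and suppose that distinct points of $X$ are at distance at least $s$. Then every function $X\to[0,1]$ is the restriction of a real trigonometric polynomial of degree at most $K^{1-3\varepsilon}$ and supremum norm at most $\exp(K^{1-3\varepsilon})$.
\end{lem}

\begin{proof}
Let $r=K^{-\chi/b}$ and $p\in X$. By \eqref{disc}, the number of points $q\in X\setminus\{p\}$ within distance $r$ of $p$ is at most $n:=CK^{1+2\varepsilon-\chi}$. For each such $q$, choose a coordinate $j$ in which $p$ and $q$ differ by at least $s$, and form the factor
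$$\frac{\sin2\pi(\theta_j-q_j)}{\sin2\pi(p_j-q_j)}.$$
It is bounded by $1/s$. Let $\varphi_p$ be the product of these factors and of
$$\prod_{j=1}^b\frac{T_M\big(1+\cos2\pi(\theta_j-p_j)-\cos2\pi r\big)}{T_M(2-\cos2\pi r)},\qquad M=\lceil K^{1+4\varepsilon-\chi}/r\rceil,$$
where $T_M$ is the Chebyshev polynomial. Each denominator is at least $\frac12(1+2\sin\pi r)^M\ge\frac12e^{Mr}$. So the last product equals $1$ at $p$, has modulus at most $1$ everywhere, and has modulus at most $2e^{-Mr}$ at distance at least $r$ from $p$.

Thus $\varphi_p(p)=1$ and $\|\varphi_p\|_\infty\le s^{-n}\le\exp(CK^{1+3\varepsilon-\chi})$. At every other point of $X$, $|\varphi_p|\le2e^{-Mr}s^{-n}\le K^{-3}$. Since $b\ge2$, we have $M\le K^{1+4\varepsilon-\chi/2}+1=K^{1-6\varepsilon}+1$, so the degree $M+n$ is at most $K^{1-3\varepsilon}$. Finally $|X|\le K^2$, so the matrix $(\varphi_p(q))_{p,q\in X}$ has an inverse of norm at most $2$ on $\ell^\infty(X)$. A linear combination of the $\varphi_p$ therefore solves the problem.
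\end{proof}

\begin{proof}[Proof of Proposition \ref{elim}]
By countability, we may restrict $(\omega,t,u)$ to a compact set
$$\Pi=\{\omega\in{\rm DC}_{\tau,\gamma},\ B^{-1}\le|t|\le B,\ \|u\|\le B\}.$$
Choose an $e^{-K}$-net in $\Pi$ with at most $e^{CK}$ points, and put $\delta=e^{-K^{1-\varepsilon}}$. Moving the parameters by $e^{-K}$ changes the potential at the sites $|x|\le e^{K^\varepsilon}$ by less than $\delta/2$, uniformly in $\xi$ and $\theta$. There are at most $e^{3K^\varepsilon}$ pairs $\Lambda,\Lambda'$. For one point of the net and one pair, let
$$\mathcal A(\xi)=\{\theta:\dist(\Spec H_\Lambda(\theta),\Spec H_{\Lambda'}(\theta))\le2\delta\},\qquad\mu=e^{-4K^\varepsilon}.$$
By a union bound and the Borel--Cantelli lemma, it suffices to prove
\begin{equation}\label{prob}
\mathbb P\{\Leb\mathcal A(\xi)>\mu\}\le\exp(-K^{1+\varepsilon}/3).
\end{equation}

Call $(\theta_1,\dots,\theta_J)$ \emph{separated} if the points $\theta_i+x\omega$, with $1\le i\le J$ and $x\in\Lambda\cup\Lambda'$, are at mutual distance at least $s$. For points with the same $i$, this follows from the Diophantine condition. Given $\theta_1,\dots,\theta_{i-1}$, the forbidden values of $\theta_i$ have measure at most $4JK^2(2s)^b\le\mu/2$. So if $\Leb\mathcal A(\xi)>\mu$, the separated tuples in $\mathcal A(\xi)^J$ have measure at least $(\mu/2)^J$. By Fubini's theorem and Chebyshev's inequality, \eqref{prob} follows once we show, for each separated tuple,
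\begin{equation}\label{tuple}
\mathbb P\{\theta_1,\dots,\theta_J\in\mathcal A(\xi)\}\le\exp(-JK^{1-\varepsilon}/2).
\end{equation}

Lemma \ref{interp} gives trigonometric polynomials $g_i$ equal to $1$ at $\theta_i+x\omega$ for $x\in\Lambda$, and to $0$ at all the other points above. Write $g_i=w_{\xi^{(i)}}$. Then $\xi^{(i)}$ is supported on the $n=(2K+1)^b$ indices $|k|\le K$, and $|\xi^{(i)}|\le\exp(CK^{1-3\varepsilon})$. Freeze the remaining coordinates of $\xi$, and let $\mathcal W\subset\R^n$ be the set where all $\theta_i$ lie in $\mathcal A(\xi)$. Put $\eta=\exp(-K^{1-2\varepsilon})$. For $h\in[-\eta,\eta]^J$ we have $|\sum_ih_i\xi^{(i)}|\le1/n$, so
$$\operatorname{vol}(\mathcal W\cap[-1,1]^n)\le\int_{|\xi|\le1+1/n}\mathbf 1_{\mathcal W}\Big(\xi+\sum_ih_i\xi^{(i)}\Big)\,d\xi.$$
Adding $\sum_ih_i\xi^{(i)}$ translates $\Spec H_\Lambda(\theta_i)$ by exactly $th_i$, and leaves every $H_{\Lambda'}(\theta_i)$ unchanged. For fixed $\xi$, the integrand is therefore supported on a product of $J$ sets of values $h_i$, each of length at most $4BK^2\delta$. Averaging over $h$, we bound the conditional probability of $\mathcal W$ by $(1+1/n)^n(2BK^2\delta/\eta)^J$. This proves \eqref{tuple}.
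\end{proof}

\subsection{Proof of Theorem \ref{thmAL}}
Fix $\xi$ as in Proposition \ref{elim}, then $u,t,\omega$, and then $I,\kappa$ as in \S\ref{green}. Let $\beta$ and $Y_N$ be given by Proposition \ref{sparse} with $\varepsilon/4$ in place of $\varepsilon$. By the Borel--Cantelli lemma, a.e.\ $\theta$ satisfies
\begin{equation}\label{typ}
\theta\notin Y_N\text{ for all large dyadic }N,\qquad\theta\notin{\rm DR}_K\text{ for all large }K.
\end{equation}

\underline{Step 1: few resonances at every scale.} For large dyadic $n$, let $N$ be the least dyadic number exceeding $(\ln n)^{2/(\beta\varepsilon)}$, and let $\ell=N^{\lceil2/\sigma\rceil}$. Then $\ell\le(\ln n)^C$ and $\delta_\ell\le e^{-N}$. We use the Rellich functions $E_1,\dots,E_m$ of $Q_\ell$.

For an integer $K\in[N^\beta,N]$, call $(\theta,i)$ \emph{$K$-marked} if
$$\dist(E_i(\theta),\Spec H_\Lambda(\theta))\le e^{-K^{1-\varepsilon/2}}\quad\text{for some interval }\Lambda\subset Q_K.$$
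Suppose that $(\theta,i)$ is $K$-marked and that $x\in R^{\mathcal M}(\theta,i;8n,4\delta_\ell)$ has $|x|>2K$. Then two disjoint intervals $\Lambda\subset Q_K$ and $\Lambda'\subset x+Q_K$ have spectra within
$$2e^{-K^{1-\varepsilon/2}}+4\delta_\ell\le e^{-(3K)^{1-\varepsilon}}$$
of each other. Since $K^\varepsilon\ge(\ln n)^2$, this means $\theta\in{\rm DR}_{3K}$. So for $\theta\notin{\rm DR}_{3K}$, every $K$-marked $(\theta,i)$ has $|R^{\mathcal M}(\theta,i;8n,4\delta_\ell)|\le5K$.

Apply Lemma \ref{transport} on $Q_{4n}$ with $T=m^2N(\ln n)^2$, once for each $K$. The exceptional sets have total measure at most $(\ln n)^{-2}$, which is summable over dyadic $n$. Hence a.e.\ $\theta$ satisfies \eqref{typ} and, for all large dyadic $n$,
\begin{equation}\label{few}
|R(\theta,i;4n,2\delta_\ell)|\le(\ln n)^C\quad\text{if }(\theta,i)\text{ is }K\text{-marked for some }K\in[N^\beta,N].
\end{equation}

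Fix such a $\theta$. Let $E\in I$, and let $\psi$ be a polynomially bounded solution with $\psi(0)\ne0$. Take $n$ large depending on $\theta$ and $\psi$. Proposition \ref{sparse} and Lemma \ref{quasi}, both at the scale $\lceil(\ln N)^{8/\sigma}\rceil$, give $K\in[N^\beta,N]$ and $\Lambda\subset Q_K$ with
$$\dist(E,\Spec H_\Lambda(\theta))\le e^{-cK^{1-\varepsilon/4}}.$$
Also $0\in S_\ell(\theta,E)$, so $|E_i(\theta)-E|\le\delta_\ell$ for some $i$. This pair $(\theta,i)$ is $K$-marked. By \eqref{sing} and \eqref{few},
\begin{equation}\label{polylog}
\mathcal S:=S_\ell(\theta,E)\cap Q_{4n}\quad\text{satisfies}\quad|\mathcal S|\le(\ln n)^C.
\end{equation}

\underline{Step 2: resolvent bounds.} Let $n_1=\lfloor n/\ln n\rfloor$. By \eqref{polylog} and Lemma \ref{quasi}, $E$ is within $\exp(-n/(\ln n)^C)$ of the spectrum of some interval in $Q_{n_1}$. Since $\theta\notin{\rm DR}_{4n}$,
\begin{equation}\label{norm}
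\|G_\Lambda\|\le2e^{(4n)^{1-\varepsilon}}\quad\text{for every interval }\Lambda\subset(n_1,4n].
\end{equation}

\underline{Step 3: decay.} Let $w=\lceil n^{1-\varepsilon/2}\rceil$. Let $\mathcal S'$ and $\mathcal S''$ be the sets of sites within distance $w$ and $2w+1$ of $\mathcal S$. Then $|\mathcal S''|=o(n_1)$. For $x\in\Omega:=[2n_1,3n]$ put
$$h(x)=\min\big(|[2n_1,x)\setminus\mathcal S''|,\ |(x,3n]\setminus\mathcal S''|\big),$$
and put $h=0$ outside $\Omega$. This function is $1$-Lipschitz, and it is constant on each interval contained in $\mathcal S''$. Let $x$ maximize $\Psi=e^{(L(E)-7\kappa)h}|\psi|$ on $[n_1,4n]$. The maximum is positive. We claim that $x\notin\Omega$.

If $x\in\Omega\setminus\mathcal S$, then \eqref{poisson} gives $\Psi(x)\le e^{-\kappa(\ell+1)}\Psi(x)$, which is impossible.

If $x\in\Omega\cap\mathcal S$, let $\Lambda=(y^-,y^+)$ be the maximal interval of $\mathcal S'$ containing $x$. All sites within distance $w$ of $y^\pm$ are $\ell$-regular. The Poisson formula on $\Lambda$, together with \eqref{norm} and iteration of \eqref{poisson}, gives
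$$|\psi(x)|\le4e^{(4n)^{1-\varepsilon}}\max_\pm|\psi(y^\pm)|\le4e^{(4n)^{1-\varepsilon}-L_0w/2}\max_{[y^--w,\,y^++w]}|\psi|.$$
The last interval lies in $\mathcal S''\cap[n_1,4n]$, so $h$ is constant on it. Hence $\Psi(x)\le\Psi(x)/2$, which is again impossible.

It follows that $\Psi\le\max_{Q_{4n}}|\psi|$ on $[n_1,4n]$, and this bound is polynomial in $n$. For $x\in[n/2,n]$ we have $h(x)\ge x-o(n)$. The same argument applies to negative $x$. Therefore
$$\limsup_{|x|\to\infty}\frac{\ln|\psi(x)|}{|x|}\le-L(E)+7\kappa.$$

If $\psi(0)=0$, then $\psi(1)\ne0$, and we apply the above at the phase $\theta+\omega$. Now exhaust $\mathcal E_+$ by countably many intervals $I$ and let $\kappa\to0$ along a sequence. This gives the upper bound in \eqref{rate} for a.e.\ $\theta$. The lower bound follows from Proposition \ref{ldt} \textbf{(2)}, since $\|M_n^{-1}\|=\|M_n\|$. Finally, by Schnol's theorem, the spectral measures of $H(\theta)$ are carried by the energies that admit a nonzero polynomially bounded solution. So they are pure point on $\mathcal E_+$. \qed

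\section{Absolute continuity of the IDS}\label{AC}
We first work on $\Z^d$ under the hypotheses of Theorem \ref{thmZd}. Fix $0<a\le\nu/20$.

\begin{prop}\label{grad}
For large $K$ there is a set $X_K$ with $\Leb(X_K)\le1/K$ such that the following hold at every $\theta\notin X_K$. Let $F,F'$ be Rellich functions of boxes $\Lambda,\Lambda'\subset Q_K$.
\begin{itemize}
\item[\textbf{(1)}] If $|F(\theta)-F'(\theta)|\le e^{-K^{4a}}$, then $|\nabla F(\theta)-\nabla F'(\theta)|\le e^{-K^a}$.
\item[\textbf{(2)}] If $\Lambda$ is $K$-admissible and $F(\theta)\in I$, then $|\nabla F(\theta)|\ge e^{-K^{a/10}}$.
\end{itemize}
\end{prop}

\begin{proof}
There are at most $K^C$ functions to consider. By Lemma \ref{rellich}, there is $r=K^{-C}$ such that all of them extend to $D(\theta,2r)$ for $\theta$ outside a set of measure $1/(2K)$. Put this set into $X_K$. Tile $\T^b$ by cubes with side in $[c_0r/2,c_0r]$. Consider a tile $P$, with center $\theta_P$, that is not contained in this set. All our functions are holomorphic and bounded on $D(\theta_P,3r/2)$.

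\textbf{(1)} Apply Lemma \ref{cartan} to $F-F'$ with $S=K^{2a}$. In the first alternative, Cauchy's estimate gives $|\nabla F-\nabla F'|\le Cr^{-1}e^{-S}\le e^{-K^a}$ on $P$. In the second, add $\{\theta\in P:|F-F'|\le e^{-S^2}\}$ to $X_K$.

\textbf{(2)} Suppose that $F$ takes a value $E\in I$ on $P$. Since $\Leb(P)\ge K^{-C}$ and $|\Lambda|\ge K^\nu$, hypothesis \textbf{(W)} shows that $|F-E|\ge\frac12e^{-K^{a/40}}$ somewhere on $P$. Hence, with $S=K^{a/20}$, some partial derivative satisfies $|r\partial_jF|>e^{-S}$ at a point of $P$. The function $r\partial_jF$ is bounded on $D(\theta_P,r)$, so the second alternative of Lemma \ref{cartan} holds for it. Add $\{\theta\in P:|r\partial_jF|\le e^{-S^2}\}$ to $X_K$.

The added sets have total measure at most $K^C\exp(-cK^{a/20})\le1/(2K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmZd}]
By outer regularity, and after enlarging $I'$ slightly, we may assume that $U\subset I'$ is open. Let $K_0$ be a large even integer, and set
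$$K_l=K_0^{2^l},\qquad X=\bigcup_{l\ge0}X_{K_l},\qquad\eta=\tfrac12e^{-K_0^{a/10}}.$$
Then $\Leb(X)\le2/K_0$. Let $N=K_q/2$, where $q\to\infty$. Write $E_j=E_j^{Q_N}$. Let $\lambda_j(\theta)$ be the ordered eigenvalues of $H_{Q_N}(\theta)$, with orthonormal eigenvectors $\phi_j$, extended by zero.

\underline{Step 1: small gradients are rare.} Call $(j,y)$ \emph{tame} if
$$|\phi_j(x)|\le K_0(1+|x-y|)^d|\phi_j(y)|\quad\text{for all }x.$$
Since $\sum_j|\phi_j(x)|^2\le1$, for each $y$ we have
\begin{equation}\label{tame}
\sum_{j:\,(j,y)\text{ not tame}}|\phi_j(y)|^2\le K_0^{-2}\sum_x(1+|x-y|)^{-2d}\le CK_0^{-2}.
\end{equation}
We claim that $|\nabla E_j(\theta)|\ge\eta$ whenever $E_j(\theta)\in I'$ and $(j,y)$ is tame for some $y\in Q_{N-K_{q-1}}$ with $\theta':=\theta+y\omega\notin X$.

To see this, let $E=\lambda_j(\theta)\in I$ and $\psi=\phi_j(\cdot+y)$. For $l<q$, the equation $H(\theta')\psi=E\psi$ holds on $Q_{K_l}$. Hypothesis \textbf{(B)} and tameness give a $K_l$-admissible box $\Lambda_l$ with
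$$\|(H_{\Lambda_l}(\theta')-E)\psi|_{\Lambda_l}\|\le K_l^Ce^{-K_l^\nu}|\psi(0)|.$$
So some Rellich function $F_l$ of $\Lambda_l$ satisfies $|F_l(\theta')-E|\le e^{-K_l^{\nu/2}}$. The same bound holds for $l=q$, with $\Lambda_q=Q_N-y\subset Q_{K_q}$ and $F_q=E_j(\cdot-y\omega)$. Hence
$$|F_l(\theta')-F_{l+1}(\theta')|\le2e^{-K_{l+1}^{\nu/4}}\le e^{-K_{l+1}^{4a}}\qquad(0\le l<q).$$
Also $F_0(\theta')\in I$. Apply Proposition \ref{grad} \textbf{(2)} at the scale $K_0$, and \textbf{(1)} at the scales $K_1,\dots,K_q$. We obtain
$$|\nabla E_j(\theta)|=|\nabla F_q(\theta')|\ge e^{-K_0^{a/10}}-\sum_{l\ge1}e^{-K_l^a}\ge\eta,$$
as claimed.

Insert $1=\sum_y|\phi_j(y)|^2$ for each $j$. The claim and \eqref{tame} give
\begin{equation}\label{slow}
\frac1{|Q_N|}\int|\{j:E_j(\theta)\in I',\ |\nabla E_j(\theta)|<\eta\}|\,d\theta\le\frac{C}{K_0^2}+\Leb(X)+\frac{CK_{q-1}}N\le\frac C{K_0}.
\end{equation}

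\underline{Step 2: change of variables.} Let $f=\det(\widetilde H_{Q_N}(\theta)-E)$, and freeze all coordinates of $\theta$ but $\theta_i$. Let $n(E)$ be the number of zeros of $f$ in $\theta_i\in\T$, counted with multiplicity. It is finite except for finitely many $E$. If $k$ of the Lipschitz functions $E_j$ equal $E$ at a point, then $f$ vanishes there to order at least $k$. The area formula therefore gives
$$\sum_j\int_\T\mathbf 1_U(E_j)\,|\partial_iE_j|\,d\theta_i\le\int_Un(E)\,dE.$$
On a fixed strip we have $\ln|f|\le C|Q_N|$. So Jensen's formula gives
$$n(E)\le C|Q_N|+C\sum_j\int_\T\ln^+\frac1{|E_j(\theta)-E|}\,d\theta_i.$$
Put $\mu=\Leb(U)\le\frac12$. For every $\lambda\in\R$, $\int_U\ln^+(1/|\lambda-E|)\,dE\le C\mu|\ln\mu|$. Integrating over the remaining coordinates and summing over $i$, we get
\begin{equation}\label{fast}
\frac1{|Q_N|}\int|\{j:E_j(\theta)\in U,\ |\nabla E_j(\theta)|\ge\eta\}|\,d\theta\le C\eta^{-1}\mu|\ln\mu|.
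\end{equation}

\underline{Step 3: conclusion.} As $q\to\infty$, the averaged normalized counting measures of the $E_j$ converge weakly to $\mathcal N$. Since $U$ is open, \eqref{slow} and \eqref{fast} yield
$$\mathcal N(U)\le CK_0^{-1}+Ce^{K_0^{a/10}}\mu|\ln\mu|.$$
Given $p$, take $a=\min(\nu/20,5/p)$. For small $\mu$, take $K_0$ comparable to $|\ln\mu|^p$. The second term is then at most $\mu^{1/2}$, and \eqref{modulus} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmAC}]
Choose a compact interval $I\subset\mathcal E_+$ whose interior contains $I'$. We verify the hypotheses of Theorem \ref{thmZd} on this interior, with $\nu=1/(2A)$.

For \textbf{(B)}, let $\ell=\lfloor(K/5)^{1/A}\rfloor$. Lemma \ref{basic} \textbf{(1)} gives $\ell$-regular sites $x^\pm$ with $\pm x^\pm\in[K/4,K/2]$. Take $\Lambda=(x^-,x^+)$ and apply \eqref{poisson}.

For \textbf{(W)}, apply Lemma \ref{basic} \textbf{(3)} with $\ell=\lfloor\min(K^a/L_0,K^\nu)\rfloor$.

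This proves \eqref{modulus}. In particular, $\mathcal N$ vanishes on every Lebesgue null subset of $\mathcal E_+$.
\end{proof}

\appendix
\section{Two standard estimates}
\begin{proof}[Proof of Proposition \ref{ldt} \textbf{\textup{(2)}}]
Let $E_0\in I$. Choose $q$ with $\int\ln\|M_q(\theta,E_0)\|\,d\theta<q(L(E_0)+\kappa'/2)$. Translation by $q\omega$ is uniquely ergodic. So, by submultiplicativity, some multiple $n$ of $q$ satisfies
$$\max_\theta\ln\|M_n(\theta,E_0)\|<n(L(E_0)+\kappa'/2).$$
By continuity of $M_n$ and of $L$, we get $\ln\|M_n(z,E)\|\le n(L(E)+\kappa')$ for $E$ near $E_0$ and small $|\Im z|$. Cover $I$ by finitely many such neighborhoods and use submultiplicativity again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cartan}]
Rescale to $r=1$. We may assume that $S$ is large and that the first alternative fails. The two-constants theorem, applied in one variable at a time, gives a real point $\theta_1\in D(\theta_0,c_0)$ with $|F(\theta_1)|\ge e^{-CS}$. For a real unit vector $\mathbf e$, the function $z\mapsto F(\theta_1+z\mathbf e)$ is holomorphic and bounded for $|z|<1/2$. Cartan's minimum modulus theorem \cite[Lecture 11]{Lev96} states that, for $0<h<1/2$,
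$$\ln|F(\theta_1+z\mathbf e)|>-CS\ln(1/h)$$
for all $|z|\le1/20$ outside a union of discs whose radii sum to at most $h$. Choose $h=e^{-S/C}$, so that the right-hand side equals $-S^2$. For $c_0=1/(40\sqrt b)$, integration in polar coordinates about $\theta_1$ gives the second alternative.
\end{proof}

\end{document}
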